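\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conjA}{Conjecture~A}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\lol}{\mathrm{ll}}
\DeclareMathOperator{\Isog}{Isog}
\DeclareMathOperator{\Hom}{Hom}
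\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{On the $p$-adic nowhere density of isogeny orbits of families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every Newton polygon, we determine the least dimension of an algebraic family of abelian varieties over $\mathbb{C}_p$ whose $p$-divisible groups are, up to isogeny, somewhere dense in the corresponding Newton stratum. This proves the $p$-adic nowhere density conjecture for Hecke orbits on each Newton stratum of the Siegel moduli space, for all subvarieties whose codimension exceeds the dimension of the central leaves. In particular, the abelian varieties isogenous to a Jacobian are nowhere dense in almost all Newton strata.
\end{abstract}

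\tableofcontents

\section{Introduction}

Let $\Ag$ be the moduli space of principally polarized abelian varieties of dimension $g$, with a fixed level $N\ge 3$ prime to $p$. Its dimension is $d_g:=g(g+1)/2$. The isogeny orbit of a closed subvariety $Z$ of $\Ag$ over $\mathbb{C}_p$ is the set
\[
\Isog(Z):=\{x\in\Ag(\mathbb{C}_p);\ A_x\text{ is isogenous to }A_z\text{ for some }z\in Z(\mathbb{C}_p)\}.
\]
It contains the Hecke orbit of $Z$. Over the complex numbers, the Hecke orbit of a single point is already dense for the analytic topology. When $\dim Z<d_g$, even the existence of an algebraic point outside $\Isog(Z)$ is a deep fact. It was proved conditionally by Chai and Oort (\cite{CO}), and unconditionally by Tsimerman (\cite{Tsi}) and by Masser and Zannier (\cite{MZ}).

For the $p$-adic topology, the orbit is expected to be small. The following is the Siegel case of a folklore conjecture, recorded by Fu.

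\begin{conjA}[{\cite[Conjecture~1.3]{Fu1}}]
If $\dim Z<d_g$, then the Hecke orbit of $Z$ is nowhere dense in $\Ag(\mathbb{C}_p)$.
\end{conjA}

The closest earlier results are the following.
\begin{enumerate}
\item[$\bullet$] Maulik and Poonen prove that N\'eron--Severi jumping loci are nowhere dense (\cite{MP}). In the case of good reduction, this gives related statements for points, and for subvarieties with extra endomorphisms (see \cite[\S~1]{Fu2}). According to \cite{Fu2}, Engel and Shankar have a proof of the conjecture for Shimura subvarieties.
\item[$\bullet$] Fu proves the analogue of Conjecture~A for projective unitary Shimura varieties uniformized by products of Drinfeld spaces (\cite{Fu2}). There, every point is basic. The proof uses the compactness of $Z$ and the properness of the group action on the period domain.
\item[$\bullet$] Kisin, Lam, Shankar, and Srinivasan prove finiteness theorems for the reduction of the $p$-power Hecke orbit of a single point (\cite{KLSS}).
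\end{enumerate}
The compactness argument is not available on $\Ag$, since isogenies of large $p$-power degree move a point towards the boundary of a residue disc.

To state our result, let $x\in\Ag(\mathbb{C}_p)$, and let $H_x$ be the local-local part of the $p$-divisible group of the semi-abelian model of $A_x$ over $\cO_{\mathbb{C}_p}$. If $H_x$ has dimension $h$, we add $g-h$ slopes $0$ and $g-h$ slopes $1$ to the Newton polygon of its special fiber, and obtain a convex polygon $\beta_x:[0,2g]\to[0,g]$. The Newton strata $S_{\beta}:=\{x;\beta_x=\beta\}$ form a partition of $\Ag(\mathbb{C}_p)$ into open sets. We put
\[
\delta(\beta):=2\sum_{j=1}^{g}\beta(j).
\]
The central leaves with Newton polygon $\beta$ have dimension $d_g-\delta(\beta)$ (\cite{Oor}). We also put
\[
\Isog_p(Z):=\{x\in\Ag(\mathbb{C}_p);\ H_x\text{ is isogenous to }H_z\text{ for some }z\in Z(\mathbb{C}_p)\}\supset\Isog(Z).
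\]
For this larger orbit, we find the exact dimension at which nowhere density fails.

\begin{mthm}[{Theorem~\ref{thm:main}}]
Let $p$ be any prime and $\beta$ any symmetric Newton polygon. If $\dim Z<\delta(\beta)$, then $\Isog_p(Z)\cap S_{\beta}$ is nowhere dense. This is false for some $Z$ of dimension $\delta(\beta)$.
\end{mthm}

Hence Conjecture~A holds on $S_{\beta}$ whenever $\dim Z<\delta(\beta)$. Bad reduction is allowed, and $Z$ need not be defined over a discretely valued field. For the supersingular polygon, the condition is just $\dim Z<d_g$. For the Torelli locus, it holds for a proportion of the polygons which tends to $1$ as $g\to\infty$ (Corollary~\ref{cor:jac}).

We do not prove Conjecture~A in the remaining range $\delta(\beta)\le\dim Z<d_g$. The second assertion of the theorem shows that, in this range, it cannot be proved by looking only at the isogeny class of the $p$-divisible group.

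\subsection*{Strategy of proof}

Suppose that the orbit is somewhere dense. We choose points $x_n$ in it whose periods have, in the limit, linearly independent valuations. Let $z_n\in Z$ be the corresponding points. The isogenies may have unbounded degree, so the limit of the $z_n$ may retain little information about the $x_n$. For example, repeated division of a supersingular elliptic curve by non-canonical subgroups of order $p$ gives a curve whose Hasse invariant has valuation of order $p^{-\tau}$, where $\tau$ is the number of divisions (\cite[\S~3.10]{Kat}). The information reappears once we reduce modulo $p$ and apply the $\tau$-th power of Frobenius.

In higher dimension, several exponents $0=\tau_0\ll\tau_1\ll\dots\ll\tau_l$ are needed. Each of them gives a limit of the $z_n$ over a valued field. By Abhyankar's inequality, these fields contain at most $\dim Z$ independent valuations in total, besides that of $p$. We show that they contain at least $\delta(\beta)$.

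To do so, we compute the limit $p$-divisible groups on the Fargues--Fontaine curve. The relative position of the Tate modules of $x_n$ and $z_n$ defines a filtration with weights on a vector bundle. In \S~\ref{sec:Frob}, an estimate for a Frobenius equation shows that the weight of a semistable graded piece grows linearly in $\tau$, at a rate equal to its slope, with a bounded error. In \S~\ref{sec:gen}, we determine the new graded pieces that appear when two weights meet. The count is carried out in \S~\ref{sec:pf}.

\section{Summary of notation}

\subsection{Valued fields}
\begin{enumerate}
\item[$C$]: the field $\mathbb{C}_p$, with $v(p)=1$ and residue field $k$. Its tilt $C^{\flat}$ is the completed algebraic closure of $\mathbb{F}_p(p^{\flat})$.
\item[$K$]: a complete algebraically closed field with a real valuation $v$. The field \emph{generated} by some elements always means the smallest field of this kind containing them. If $K\supset C^{\flat}$, then $K^{\sharp}$ is its untilt over $C$.
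\item[$\rr K$]: the rational rank $\dim_{\Q}v(K^{\times})$. We have $\rr C=\rr C^{\flat}=1$. If $K'$ is generated over $K$ by $n$ elements, then
\begin{equation}\label{eq:Abh}
\rr K'\le\rr K+n.
\end{equation}
\end{enumerate}

\subsection{Rings of functions and vector bundles}
Our references are \cite{FF} and \cite[Chapter~II]{FS}. Let $K\supset C^{\flat}$.
\begin{enumerate}
\item[$v_r$]: the Gauss valuation $v_r(\sum p^i[a_i])=\inf_i(i+rv(a_i))$ on $W(\cO_K)[1/p[p^{\flat}]]$, for $r>0$. For a matrix, we take the minimum over the entries. The function $r\mapsto v_r(a)$ is concave, and $v_r(\varphi(a))=v_{pr}(a)$.
\item[$B_{K,I}$]: the completion of this ring for the $v_r$ with $r$ in a compact interval $I$.
\item[$X_K$]: the Fargues--Fontaine curve, with the point $\infty$ given by $K^{\sharp}$. Every vector bundle on $X_K$ is a direct sum of stable bundles $\cO(s)$, $s\in\Q$. The symbols $\Hom$ and $\End$, applied to bundles, denote bundles.
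\item[$\cV^{\le s}$]: the quotient $\cV/\cV^{>s}$, where $\cV^{>s}\subset\cV^{\ge s}$ are the steps of the Harder--Narasimhan filtration of $\cV$.
\item[$\deg^+\cV$]: the degree of $\cV^{>0}$. It is the largest degree of a subsheaf of $\cV$, so it is subadditive in short exact sequences.
\item[$\cV^*$]: the bundle $\Hom(\cV,\cO(1))$. A \emph{symplectic} bundle is a bundle with a perfect alternating form with values in $\cO(1)$. We regard the zero bundle as semistable.
\item[$\delta(\cV)$]: the number $2\sum_{i=1}^m(m+1-i)s_i$, for $\cV$ symplectic with slopes $s_1\le\dots\le s_{2m}$. This is $\delta$ of the polygon with these slopes. It is unchanged by adding $\cO\oplus\cO(1)$, and it equals $d_m$ if $\cV$ is semistable. Summing the slopes $1-s_i-s_j$ for $i\le j\le m$ and $s_j-s_i$ for $i<j\le m$, we get
\begin{equation}\label{eq:sp}
\deg^+\mathfrak{sp}(\cV)=d_m-\delta(\cV).
\end{equation}
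\end{enumerate}

\subsection{Sequences}
We fix a non-principal ultrafilter on $\mathbb{N}$. Limits of sequences indexed by $n$ are taken along it. We freely replace $\mathbb{N}$ by a member of the ultrafilter, and we usually omit the index $n$.
\begin{enumerate}
\item[$R$]: the integral perfectoid ring $\prod_n\cO_C$. Its tilt is $R^{\flat}=\prod_n\cO_{C^{\flat}}$.
\item[$F$]: the quotient of $R^{\flat}[1/p^{\flat}]$ by the sequences with $\lim v(a_n)=\infty$. It is a complete algebraically closed extension of $C^{\flat}$, with valuation $\lim v(a_n)$. Its untilt $F^{\sharp}$ is obtained from $R[1/p]$ in the same way.
\item[$S$]: the strictly totally disconnected space $\mathrm{Spa}(R^{\flat}[1/p^{\flat}],R^{\flat})$, with relative curve $X_S$. Its connected components correspond to the ultrafilters on $\mathbb{N}$. The field $F$ is the residue field on the component that we have fixed.
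\item[$j_{\tau}$]: for a sequence $\tau$ of natural numbers tending to $\infty$, the ring homomorphism
\[
R\to R/p=R^{\flat}/p^{\flat}\to\cO_F;\quad (a_n)\mapsto(a_n^{p^{\tau_n}}).
\]
For $\tau=0$, we let $j_0:R\to\cO_{F^{\sharp}}$ be the natural map. In both cases,
\[
v(j_{\tau}(a))=\lim p^{\tau_n}v(a_n).
\]
\end{enumerate}

\section{Isogeny orbits and main theorem}

We recall the facts on $p$-divisible groups that we use. We then state the main theorem, reduce its first part to a local statement, and prove its second part.

\subsection{$p$-divisible groups}\label{subsec:pdiv}

Let $G$ be a semi-abelian scheme or a $p$-divisible group over a henselian local ring of residue characteristic $p$. We denote by $G^{\lol}$ the quotient of the connected part of $G[p^{\infty}]$ by its multiplicative part. For a homomorphism $j$ between such rings, not necessarily local, we have
\begin{equation}\label{eq:ll}
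(j^*G)^{\lol}=(j^*G^{\lol})^{\lol}.
\end{equation}
Indeed, base change preserves open subgroups and multiplicative subgroups.

\begin{thm}[{\cite[Theorems~14.4.1, 17.5.2]{SW}; see also \cite{ALB}}]
Let $\Lambda$ be an integral perfectoid ring, and let $\xi$ generate the kernel of $W(\Lambda^{\flat})\to\Lambda$. There is a covariant equivalence $H\mapsto M(H)$ from $p$-divisible groups over $\Lambda$ to finite projective $W(\Lambda^{\flat})$-modules $M$ with a Frobenius satisfying
\[
M\subset\varphi_M(\varphi^*M)\subset\varphi(\xi)^{-1}M.
\]
It is compatible with base change and with duality.
\end{thm}

For $\Lambda=\cO_K$ or $\cO_{K^{\sharp}}$, the modules $M(H)\otimes B_{K,I}$ with $I\subset[1,\infty)$ define a bundle $\cE(H)$ on $X_K$. For $\Lambda=R$, we similarly get a bundle on $X_S$. We use the following properties (\cite[\S~5.1]{SW0}, \cite[Lectures~12--14]{SW}).
\begin{itemize}
\item The functor $\cE$ is exact. The slopes of $\cE(H)$ are the Newton slopes of the special fiber of $H$, with $\cE(\mu_{p^{\infty}})=\cO(1)$. Hence $\cE(H^{\lol})=\cE(H)^{>0}/\cE(H)^{\ge1}$.
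\item A principal polarization makes $\cE(H)$ symplectic. The elements of $T(H):=\Hom(\Q_p/\Z_p,H)=M(H)^{\varphi=1}$ are sections of $\cE(H)$.
\item Let $\Lambda=\cO_{K^{\sharp}}$ and $\mu=[\varepsilon]-1$, where $\varepsilon=(1,\zeta_p,\dots)$. Then
\begin{equation}\label{eq:mu}
\mu M(H)\subset T(H)\otimes W(\cO_K)\subset M(H).
\end{equation}
The map $T(H)\otimes\cO\to\cE(H)$ respects the pairings and is an isomorphism outside $\infty$. Its image in the fiber at $\infty$ is the Hodge filtration.
\item If moreover $H$ is a deformation of a group $\mathbb{H}$ over $k$, then $\cE(H)$ is the base change of the bundle on $X_{C^{\flat}}$ attached to $\mathbb{H}$, and the Hodge filtration is given by the crystalline period map.
\end{itemize}

\begin{lem}\label{lem:desc}
Let $K\subset K'$ be complete algebraically closed fields of residue characteristic $p$. Base change of $p$-divisible groups from $\cO_K$ to $\cO_{K'}$ is fully faithful.
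\end{lem}
\begin{proof}
Base change from $K$ to $K'$ is fully faithful; in characteristic $p$, this follows from the Dieudonn\'e--Manin classification. Integrality descends because $K\cap\cO_{K'}=\cO_K$.
\end{proof}

We also need the following facts on bundles over $X_S$. Here semistable means semistable of a constant slope on every fiber.

\begin{thm}[{\cite[II.2.5, II.2.19, III.2.6]{FS}}]\label{thm:fam}
\begin{enumerate}
\item The Harder--Narasimhan polygon is semicontinuous on $S$. In particular, a bundle which is semistable on $X_F$ is semistable after shrinking $\mathbb{N}$.
\item If the polygon is constant, then the Harder--Narasimhan filtration exists over $X_S$. A semistable bundle of slope $s$ is a direct sum of copies of $\cO(s)$.
\item We have $H^1(X_S,\cO(s))=0$ for $s>0$.
\end{enumerate}
\end{thm}

Moreover, a map which is the inclusion of a subbundle on $X_F$ remains so on $X_S$ after shrinking $\mathbb{N}$, since $|X_S|\to|S|$ is closed.

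\subsection{Main theorem}

\begin{thm}\label{thm:main}
Let $\beta$ be a symmetric Newton polygon of height $2g$.
\begin{enumerate}
\item If $Z\subset\mathcal{A}_{g,C}$ is a closed subvariety with $\dim Z<\delta(\beta)$, then $\Isog_p(Z)\cap S_{\beta}$ is nowhere dense.
\item There are a closed subvariety $Z$ of dimension $\delta(\beta)$ and a residue disc of good reduction in $S_{\beta}$ with the following property: the points $x$ with $A_x[p^{\infty}]\cong A_z[p^{\infty}]$ over $\cO_C$ for some $z\in Z(C)$ are dense in this disc.
\end{enumerate}
\end{thm}

Part (i) follows from the next theorem, which is proved in \S~\ref{sec:pf}.

\begin{thm}\label{thm:local}
Let $\mathbb{H}$ be a principally polarized local-local $p$-divisible group over $k$, with deformation space $D$. Let $Z\subset\mathcal{A}_{g,C}$ be a closed subvariety. Suppose that the deformations which are isogenous to $H_z$ for some $z\in Z(C)$ are dense in a non-empty open subset of $D(\cO_C)$. Then $\dim Z\ge\delta(\cE(\mathbb{H}))$.
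\end{thm}

\begin{proof}[{Proof of Theorem~\ref{thm:main}~(i)}]
Fix a smooth toroidal compactification $\overline{\mathcal{A}}_g$ over $W(k)$, with its semi-abelian scheme $G$ (\cite[Chapter~IV]{FC}). Let $\bar{x}\in\overline{\mathcal{A}}_g(k)$ be the reduction of a point of $S_{\beta}$, and put $\mathbb{H}=G_{\bar{x}}^{\lol}$. Then $\delta(\cE(\mathbb{H}))=\delta(\beta)$.

By the description of the boundary charts, the completion of $\overline{\mathcal{A}}_g$ at $\bar{x}$ is formally smooth over the deformation space of the polarized abelian part of $G_{\bar{x}}$. The latter maps to $D$. This map has a section by the Serre--Tate theorem, so it is also formally smooth. Hence, on the residue disc of $\bar{x}$, the map $x\mapsto H_x$ is a coordinate projection between open polydiscs. It is continuous and open, so the inverse image of a nowhere dense set is nowhere dense. We conclude by Theorem~\ref{thm:local}.
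\end{proof}

\begin{proof}[{Proof of Theorem~\ref{thm:main}~(ii)}]
Choose $\bar{x}\in\Ag(k)$ with polygon $\beta$, and let $D$ be the completion of $\mathcal{A}_{g,W(k)}$ at $\bar{x}$. The central leaf through $\bar{x}$ is smooth of dimension $c=d_g-\delta(\beta)$. Choose \'etale coordinates $f_1,\dots,f_{d_g}$ centered at $\bar{x}$ such that $f_1,\dots,f_c$ are coordinates on the leaf. Let $Z$ be the Zariski closure of the generic fiber of $\{f_1=\dots=f_c=0\}$.

We use the following results of Caraiani and Scholze (\cite[Proposition~4.2.11, \S~4.3]{CS}). The identity component of the group of polarized self-quasi-isogenies of $A_{\bar{x}}[p^{\infty}]$ is
\[
U=\mathrm{Spf}\,W(k)[\![T_1^{1/p^{\infty}},\dots,T_c^{1/p^{\infty}}]\!].
\]
It acts on $D$ by changing the rigidification, so it preserves the isomorphism class of the $p$-divisible group. Finally, $U_k$ is a completion of the perfect Igusa variety, which is integral over the leaf. In particular, the orbit map of $\bar{x}$ is an adic map from $U_k$ to the completed leaf.

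Let $x\in D(\cO_C)$, and let $F_i\in\cO_C[\![T^{1/p^{\infty}}]\!]$ be the function $u\mapsto f_i(ux)$, for $i\le c$. We have $x\equiv\bar{x}$ modulo $p^{\epsilon}$ for some rational $\epsilon\in(0,1]$. Hence there is an integer $m\ge1$ such that
\begin{equation}\label{eq:open}
T_1^m,\dots,T_c^m\in(F_1,\dots,F_c,p^{\epsilon}).
\end{equation}
For $l>m$, choose polynomials $P_i$ in some roots of the $T_j$ such that $P_i\equiv F_i$ modulo $(p^l,T_1^l,\dots,T_c^l)$. By (\ref{eq:open}), their reductions over $k$ have an isolated common zero at the origin. A quasi-finite complete intersection is flat, so this zero lifts to $\cO_C$. Choosing further roots, we get a point $u\in U(\cO_C)$.

Put $\theta=\min(1,\min_jv(T_j(u)))>0$. Then $v(f_i(ux))\ge l\theta$ for $i\le c$, and (\ref{eq:open}) gives $\theta\ge\epsilon/m$. Let $z\in Z(C)$ be obtained from $ux$ by replacing its first $c$ coordinates by $0$. Since $u$ is an automorphism of $D_{\cO_C}$, we have $u^{-1}z\equiv x$ modulo $p^{l\epsilon/m}$. The point $u^{-1}z$ has the same $p$-divisible group as $z$. Letting $l\to\infty$ proves the assertion.
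\end{proof}

\subsection{Example: Jacobians}

\begin{cor}\label{cor:jac}
Let $g\ge2$. If $\delta(\beta)>3g-3$, then a dense open subset of $S_{\beta}$ consists of abelian varieties isogenous to no Jacobian. This condition holds if all slopes of $\beta$ are at least $3/g$. The proportion of symmetric Newton polygons for which it fails is $O(\exp(-cg^{2/3}))$ for some $c>0$.
\end{cor}
\begin{proof}
The first assertion is Theorem~\ref{thm:main}~(i) for the closure of the Torelli locus. If all slopes are at least $s$, then $\delta(\beta)\ge sg(g+1)$, which gives the second.

Put $y=\beta(g)$. Since $\beta(g-j)\ge y-j/2$, we have $\delta(\beta)\ge2y^2$. A symmetric polygon is determined by its break points over $(0,g]$, which are lattice points of distinct heights at most $y$. Hence the condition fails for at most $\exp(O(\sqrt{g}\log g))$ polygons. On the other hand, any set of primitive vectors $(a,b)$ with $0<2b<a\le g^{1/3}$ has total width at most $g$. It is therefore the part of slope less than $1/2$ of a symmetric polygon. For large $g$, this gives at least $\exp(c'g^{2/3})$ polygons, with $c'>0$.
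\end{proof}

\section{Generic section}\label{sec:gen}

In this section, $K\supset C^{\flat}$ has finite rational rank. We determine the symplectic reduction of a bundle by a generic section. The method is a count of parameters. For quotients and extensions of bundles without a form, such counts were made in \cite{BFH} with the dimension theory of diamonds.

\subsection{Fields of definition}

\begin{lem}\label{lem:def}
Let $\cV$ be a bundle on $X_K$ with slopes at most $1$, and let $e$ be a section of $\cV$ over an extension $K'$ of $K$.
\begin{enumerate}
\item There is a smallest field $K(e)$ between $K$ and $K'$ over which $e$ is defined. It is generated over $K$ by $\deg^+\cV$ elements.
\item Call $e$ \emph{generic} if $\rr K(e)=\rr K+\deg^+\cV$. Generic sections exist over a suitable $K'$.
\item If $e_j\to e$ in $H^0(X_{K'},\cV)$, then $\rr K(e_j)\ge\rr K(e)$ for large $j$.
\item Let $\ell:\cV\to\cV'$ be a map over $X_K$. If $\ell(e)$ is defined over $K$, then $K(e)$ is generated by $\deg^+\ker\ell$ elements.
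\end{enumerate}
\end{lem}
\begin{proof}
We have $H^0(\cO)=\Q_p$, and $H^0(\cO(s))=0$ for $s<0$. For $0<d/h\le1$ in lowest terms, there is a homeomorphism $H^0(X_{K'},\cO(d/h))\cong\mathfrak{m}_{K'}^d$, functorial in $K'$ (\cite[Proposition~4.2.1]{FF}). Thus $e$ has $\deg^+\cV$ coordinates in $\mathfrak{m}_{K'}$, and these generate $K(e)$. This proves (i). For (ii), choose coordinates whose valuations are linearly independent modulo $v(K^{\times})$. For (iii), note that $v(K(e)^{\times})$ is spanned by the valuations of finitely many polynomials over $K$ in the coordinates. These valuations are the same at $e_j$ for large $j$.

For (iv), the obstruction to lifting $\ell(e)$ over $K$ is an extension of $\cO$ by $\ker\ell$, which splits over $K'$. Only the summand of $\ker\ell$ with negative slopes contributes to $H^1$. An extension of $\cO$ by such a bundle splits exactly when it has a slope $0$, and slopes do not change under base change. Hence $\ell(e)=\ell(e_0)$ with $e_0$ defined over $K$. Now apply (i) to the section $e-e_0$ of $\ker\ell$.
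\end{proof}

\begin{lem}\label{lem:sim}
Let $\cV,\cV'$ be symplectic bundles of rank $2m$ on $X_K$ with slopes in $[0,1]$. Let $u:\cV\to\cV'$ be an isomorphism over an extension of $K$, respecting the forms up to $\Q_p^{\times}$. Then $K(u)$ is generated by $d_m-\delta(\cV)$ elements.
\end{lem}
\begin{proof}
Split the Harder--Narasimhan filtration of $\cV$, and let $\nu$ act by $s-1/2$ on the part of slope $s$. Let $\nu^{\dagger}$ be its adjoint. The eigenbundles of $(\nu-\nu^{\dagger})/2$ give a splitting which is compatible with the form. Do the same for $\cV'$. Then $u=\gr(u)\exp(y)$ for a section $y$ of $\mathfrak{sp}(\cV)^{>0}$. The map $\gr(u)$ is a section of a semistable bundle of slope $0$, so it is defined over $K$. We conclude by (\ref{eq:sp}) and Lemma~\ref{lem:def}~(i).
\end{proof}

\begin{lem}\label{lem:iso}
Let $\cV$ and $\cS$ be bundles on $X_K$ with slopes in $[0,1]$, with $\cV$ symplectic. Let $\alpha:\cS\to\cV$ be the inclusion of an isotropic subbundle over an extension of $K$. Put $\cN=\alpha(\cS)^{\perp}/\alpha(\cS)$. Then
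\[
\rr K(\alpha)-\rr K\le\deg^+\End(\cS)+\deg^+\Hom(\cS,\cN)+\deg^+(\Sym^2\cS)^*.
\]
\end{lem}
\begin{proof}
For a section $\gamma$ of $\Hom(\cS,\cV)$, let $q(\gamma)$ be the pull-back of the form, which is a section of $(\wedge^2\cS)^*$. Since $q(\alpha)=0$, we have $q(\alpha+\gamma)=\ell(\gamma)+q(\gamma)$ for a linear map $\ell$ defined over $K(\alpha)$. The kernel of $\ell$ is a successive extension of the three bundles in the statement.

Put $b=\deg^+\Hom(\cS,\cV)$, and let $\gamma$ be generic over $K(\alpha)$. By Lemma~\ref{lem:def}~(iv) and (\ref{eq:Abh}),
\[
\rr K(\alpha,\ell(\gamma))\ge\rr K(\alpha)+b-\deg^+\ker\ell.
\]
Put $\alpha_j=\alpha+p^j\gamma$. The pair $(\alpha_j,p^{-j}q(\alpha_j))$ is defined over $K(\alpha_j)$, and it tends to $(\alpha,\ell(\gamma))$. By Lemma~\ref{lem:def}~(iii) and (i), for large $j$,
\[
\rr K(\alpha,\ell(\gamma))\le\rr K(\alpha_j)\le\rr K+b.
\]
Hence $\rr K(\alpha)-\rr K\le\deg^+\ker\ell$.
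\end{proof}

\subsection{Symplectic reduction}

\begin{thm}\label{thm:gen}
Let $\cV$ be a symplectic bundle of rank $2m$ on $X_K$ with slopes in $(0,1)$. Let $e$ be a nowhere vanishing generic section. Suppose that $\cV_1:=e^{\perp}/\cO e$ has slopes in $[0,1]$ and is not semistable. Then its least slope $\sigma$ is positive, and for every $s\in[\sigma,1/2)$, the map $e^{\perp}\to\cV^{\le s}$ induces an exact sequence
\[
0\to\cO\xrightarrow{\ e\ }\cV^{\le s}\to\cV_1^{\le s}\to0.
\]
Moreover, $\cV$ and $\cV_1$ have the same slopes in $(\sigma,1-\sigma)$, with multiplicities.
\end{thm}
\begin{proof}
Note that $\rr K(e)=\rr K+m$ and $0\le\sigma<1/2$.

\emph{Step 1. The bundle $\cV/\cO e$ has a quotient of slope $\sigma$.} Let $P=\cV_1^{\ge1-\sigma}$, of rank $r$. Let $\cS\subset e^{\perp}$ be its inverse image. It is isotropic, and $\cN=\cS^{\perp}/\cS$ has degree $m-1-r$ and slopes in $(\sigma,1-\sigma)$.

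Identify $\cS$, over $K(e)$, with a bundle defined over $K$, and let $\alpha_1:\cS\to\cV$ be the inclusion. Let $u$ be a section of $\End(\cS)^{>0}$ which is generic over $K(e)$. Put $\alpha=\alpha_1(1+u)$ and $e_0=\alpha^{-1}(e)$. The field $K(\alpha,e_0)$ contains $K(e)$, hence $u$ is defined over it. Therefore
\[
m+\deg^+\End(\cS)\le\rr K(\alpha)-\rr K+\deg\cS.
\]
We have $\deg\cS=r(1-\sigma)$. Also $\deg^+\Hom(\cS,\cN)\le\deg\cN$, because $\Hom(P,\cN)$ has negative slopes. Lemma~\ref{lem:iso} now gives
\begin{equation}\label{eq:sym}
\deg^+(\Sym^2\cS)^*\ge1+r\sigma.
\end{equation}

The slopes $t_0,\dots,t_r$ of $\cS$ are at most $1-\sigma$ and have sum $r(1-\sigma)$. So they lie in the simplex whose vertices are the permutations of $(0,1-\sigma,\dots,1-\sigma)$. The left side of (\ref{eq:sym}) is the convex function
\[
\sum_{i\le j}\max(0,1-t_i-t_j),
\]
which equals $1+r\sigma$ at each vertex. Each vertex is a strict local maximum. Indeed, near the vertex with $t_0=0$, the term $(0,0)$ decreases strictly, the terms $(0,j)$ do not increase since $t_0+t_j\ge1-\sigma$, and the other terms remain zero. By convexity, the maximum is attained only at the vertices. Hence (\ref{eq:sym}) shows that $\cS$ has a subbundle of slope $1-\sigma$. Since $\cS\subset e^{\perp}=(\cV/\cO e)^*$, the claim follows.

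\emph{Step 2.} Let $\sigma_0$ be the least slope of $\cV/\cO e$, and put $Q=(\cV/\cO e)^{\le\sigma_0}$. Since $Q$ is a quotient of $\cV$, Step 1 gives $0<\sigma_0<1/2$. We show that $Q=\cV^{\le\sigma_0}/\cO e$.

Identify $Q$ with a bundle defined over $K$, and let $\pi:\cV\to Q$ be the projection. Let $\cK$ be the kernel of the induced map $\cV^{\le\sigma_0}\to Q$. The field $K(\pi)$ is generated by
\[
\deg^+\Hom(\cV,Q)=\rk Q\cdot(\sigma_0\rk\cK-\deg\cK)
\]
elements. The bundle $\ker\pi$ has non-negative slopes and degree $m-\deg Q$, and $e$ is one of its sections. Since $e$ is generic, we get $\deg Q\le\deg^+\Hom(\cV,Q)$, that is,
\begin{equation}\label{eq:K}
\deg\cK\le\sigma_0(\rk\cK-1).
\end{equation}
In particular $\cK\neq0$. The cokernel of $e:\cO\to\cK$ has degree $\deg\cK$ and rank at least $\rk\cK-1$. It is a quotient of $\ker\pi/\cO e$, whose slopes exceed $\sigma_0$. By (\ref{eq:K}), this cokernel is zero. Thus $\cK=\cO e$.

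\emph{Step 3.} Let $s\in[\sigma_0,1/2)$ and $\cF=\cV^{\ge1-s}$, so that $\cF^{\perp}=\cV^{>s}$. By Step 2, $e$ vanishes nowhere in $\cV^{\le s}$, and $\cV^{\le s}/\cO e$ has least slope $\sigma_0$ and all slopes at most $s$. The filtration $\cF\subset\cF^{\perp}\subset\cV$ induces on $\cV_1$ a filtration with graded pieces
\[
(\cV^{\le s}/\cO e)^*,\qquad\cF^{\perp}/\cF,\qquad\cV^{\le s}/\cO e.
\]
Their slopes lie in $[1-s,1-\sigma_0]$, $(s,1-s)$, and $[\sigma_0,s]$. Hence $\sigma=\sigma_0$, and the theorem follows.
\end{proof}

\section{Frobenius equation and weights}\label{sec:Frob}

\begin{notation}\label{not:seq}
Let $H=(H_n)$ and $H'=(H'_n)$ be sequences of principally polarized $p$-divisible groups over $\cO_C$ of a fixed height. We regard them as groups over $R$. Suppose that we are given quasi-isogenies between $H_n$ and $H'_n$ which respect the polarizations up to scalars in $\Q_p^{\times}$ of bounded valuation. We use them to identify $M(H_n)[1/p]$ with $M(H'_n)[1/p]$.

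Put $\cE=\cE(H)$ and $I=[1,p^2]$. Choose bases $m$ of the modules $M(H'_n)$, and write $\varphi(m)=m\Phi$. For $j\ge0$, the family $m^{(j)}:=\varphi^j(m)$ is a basis over $B_{C^{\flat},I}$, with Frobenius matrix $\varphi^j(\Phi)$. We have
\begin{equation}\label{eq:Phi}
v_r(\varphi^j(\Phi)^{\pm1})\ge-1\quad\text{for }r\ge1.
\end{equation}
Two sequences of bases are called \emph{equivalent} if the transition matrices $P_n$ have $v_1(P_n^{\pm1})$ bounded below.
\end{notation}

We want to describe $m^{(\tau)}$ up to equivalence, for a sequence $\tau$ of natural numbers.

\begin{dfn}
A \emph{weighted structure} on $\cE$ consists of a direct sum decomposition over $X_S$, an increasing filtration of each summand by subbundles, and a sequence $w_i$ of real numbers for each graded piece $\cG_i$. We call $w_i$ the weight of $\cG_i$. We require each $\cG_i$ to be a successive extension of semistable bundles, and we impose the condition
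\[
(*):\quad w_i-w_j\text{ is bounded below if $\cG_i$ precedes $\cG_j$ in the same summand.}
\]
Arrange all the pieces by decreasing weight, and merge those whose weights have bounded difference. By $(*)$, this gives a filtration of $\cE$, called the \emph{coarse filtration}.

Choose a basis $f$ of $\cE$ over the relative annulus with radii in $I$, adapted to the coarse filtration. Multiply its vectors of weight $w_i$ by $p^{-\lfloor w_i\rfloor}$. We say that the structure \emph{describes time $\tau$} if the resulting sequence of bases is equivalent to $m^{(\tau)}$.
\end{dfn}

This property depends only on the coarse filtration and on the weights up to bounded sequences. Indeed, two choices of $f$ differ by a block triangular matrix which is bounded together with its inverse, and the rescaling multiplies its entries by powers of $p$ whose exponents are bounded below.

\subsection{Estimation of weights}

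The next lemma compares Gauss norms at radii related by Frobenius and sums the errors as a geometric series. This technique is familiar from the study of logarithmic growth (\cite[\S~7]{CT}, \cite[\S~6]{Ohk}). We need a form in which the constant does not depend on the equation.

\begin{lem}\label{lem:tel}
Let $V_0,\dots,V_t$ be non-zero matrices over $B_{C^{\flat},I}$, and let $c\ge0$. Suppose that, for $0\le j<t$,
\[
v_1(V_{j+1})=v_p(V_j),\qquad v_p(V_{j+1})=v_{p^2}(V_j),\qquad v_1(V_{j+1})\ge v_1(V_j)-c.
\]
Then $v_1(V_t)\ge v_1(V_0)-2c$.
\end{lem}
\begin{proof}
Put $\Delta_j=v_1(V_{j+1})-v_1(V_j)$. For $j\le t-2$, we have $\Delta_j=v_p(V_j)-v_1(V_j)$ and $\Delta_{j+1}=v_{p^2}(V_j)-v_p(V_j)$. Concavity gives $\Delta_{j+1}\le p\Delta_j$. Since $\Delta_{t-1}\ge-c$, we get $\Delta_j\ge-cp^{-(t-1-j)}$. Now sum over $j$.
\end{proof}

\begin{prop}\label{prop:flow}
Suppose that a weighted structure describes time $\tau$, and that each $\cG_i$ is semistable, of slope $s_i$. Let $t$ be a sequence of natural numbers such that the weights $w_i+s_it$ satisfy $(*)$. Then the structure with these new weights describes time $\tau+t$.
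\end{prop}
\begin{proof}
In each summand, we first merge consecutive pieces which have the same slope and whose weights have bounded difference. By Theorem~\ref{thm:fam}~(ii), each $\cG_i$ has a basis whose Frobenius matrix $b_i$ has entries in $\Q_p$ and satisfies $b_i^e=p^{-es_i}$ for some $e\ge1$. Lift these bases to the summands. We get a basis $f$ with $\varphi(f)=fA$, where $A$ is block triangular on each summand, with diagonal $b=\mathrm{diag}(b_i)$. For $0\le j\le t$, define $D_j$ and $V_j$ by
\[
D_j=b^j\,\mathrm{diag}(p^{-\lfloor w_i\rfloor}),\qquad fD_j=m^{(\tau+j)}V_j.
\]
The basis $fD_j$ is equivalent to the one defined by the weights $w_i+s_ij$. So $v_1(V_0^{\pm1})$ is bounded below, and we must prove the same for $V_t^{\pm1}$. From the definitions,
\begin{align}
V_{j+1}&=\varphi^{\tau+j}(\Phi)^{-1}V_jb,\label{eq:step}\\
\varphi(V_j)&=V_{j+1}E_j,\qquad E_j:=D_j^{-1}b^{-1}AD_j.\label{eq:Frob}
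\end{align}
By (\ref{eq:Phi}) and (\ref{eq:step}), one step changes $v_1(V_j^{\pm1})$ by at most a constant. Here and below, constants are independent of $n$ and $j$. In particular, we may assume $t\to\infty$.

The matrix $E_j$ is unipotent. For $r\in[1,p]$, its block indexed by $(i,i')$ has valuation at least
\[
w_i-w_{i'}+(s_i-s_{i'})j-\text{const}.
\]
For consecutive pieces of a summand, this affine function of $j$ is bounded below on $[0,t]$, by $(*)$ at both ends. Either it is non-constant, or it is constant and tends to $\infty$ with $n$. For non-consecutive pieces, these differences add up. Hence there is a constant $c_0$ such that $v_r(E_j-1)>0$ for $c_0\le j\le t-c_0$ and $r\in[1,p]$.

In this range, (\ref{eq:Frob}) gives $v_r(V_{j+1}^{\pm1})=v_{pr}(V_j^{\pm1})$. We apply Lemma~\ref{lem:tel} to the $V_j$ and to the $V_j^{-1}$. The at most $2c_0$ remaining steps contribute a constant.
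\end{proof}

\subsection{Passage to the limit}

Fix $J=[r_1,r_2]$ with $1<r_1$ and $pr_1<r_2<p^2$. A bounded sequence $a_n$ in $B_{C^{\flat},I}$ has a limit in $B_{F,J}$, defined as follows. Suppose that $p^i[y]$ has valuation at least $-c$ at both ends of $I$, and at most $l$ at some point of $J$. Then $i$ and $v(y)$ are bounded in terms of $c$ and $l$. Hence $(a_n)$ is a limit on $J$, uniformly in $n$, of elements of $W(R^{\flat})[1/p[p^{\flat}]]$, and we map these to $B_{F,J}$. This operation respects sums, products, and $\varphi$.

\begin{prop}\label{prop:lim}
Suppose that a weighted structure describes time $\tau$, where $\tau=0$ or $\tau\to\infty$. Let $\gr\cE_F$ be the graded bundle on $X_F$ of the coarse filtration. Then there is an isomorphism
\[
\iota:\gr\cE_F\to\cE(j_{\tau}^*H')
\]
with the following properties.
\begin{enumerate}
\item Let $e\in T(H)$ lie in the step of weight $w$. Suppose that $p^{-\lambda}e\in T(H')$, where $\lambda$ is a sequence of integers and $\lambda-w$ is bounded. Then $\iota$ maps the class of $e$ in the graded piece of weight $w$ into $T(j_{\tau}^*H')[1/p]$.
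\item Suppose that one graded piece is $L^{\perp}/L$, with $L$ isotropic, and has weight $\tau/2$. Then the restriction of $\iota$ to this piece respects the forms up to $\Q_p^{\times}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $f$ be adapted to the coarse filtration, with $\varphi(f)=fA$. Choose one integral weight $w_i$ for each of its graded pieces, and put $D=\mathrm{diag}(p^{-w_i})$. Write $fD=m^{(\tau)}V$. Then
\begin{equation}\label{eq:lim}
\varphi^{\tau}(\Phi)\varphi(V)=V\cdot D^{-1}AD.
\end{equation}
The matrices $D^{-1}A^{\pm1}D$ are bounded. Their off-diagonal blocks tend to $0$, because consecutive weights differ by a sequence tending to $\infty$. By assumption, $V^{\pm1}$ is bounded at $r=1$. By (\ref{eq:lim}) and (\ref{eq:Phi}), it is bounded at $r=p$, then at $r=p^2$, and hence on $I$.

The limit of $\varphi^{\tau}(\Phi)$ is the Frobenius matrix of $M(j_{\tau}^*H')$, since $M$ commutes with base change. The limit of $D^{-1}AD$ is the Frobenius matrix of $\gr\cE_F$. As $J$ contains a fundamental domain for $\varphi$, the limit of $V$ defines $\iota$.

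For (i), let $y$ be the coordinate vector of $p^{-\lambda}e$ in the basis $m$. As $e$ is fixed by $\varphi$, its coordinate vector in $m^{(\tau)}$ is $\varphi^{\tau}(y)$. The limit of this vector represents the base change of $p^{-\lambda}e$ along $j_{\tau}$. In the basis $fD$, the coordinates of higher weight tend to $0$. Those of weight $w$ tend to the coordinates of the class of $e$, multiplied by a power of $p$.

For (ii), take $\xi=\mu/\varphi^{-1}(\mu)$ and a basis $m_0$ of $M(\mu_{p^{\infty}})$ with $\varphi(m_0)=\varphi(\xi)^{-1}m_0$. Then
\[
\varphi^{\tau}(m_0)=p^{-\tau}u_{\tau}m_0,\qquad u_{\tau}=\prod_{j=1}^{\tau}p/\varphi^j(\xi),
\]
and $u_{\tau}$ tends to a unit. The Gram matrix of $m^{(\tau)}$, computed in the basis $\varphi^{\tau}(m_0)$, tends to that of the polarization of $j_{\tau}^*H'$. On the block of $fD$ of weight $\tau/2$, the factors $p^{-\tau}$ cancel up to a bounded power of $p$. So the two forms on $L^{\perp}/L$ differ by an invertible function. Both are maps of bundles to $\cO(1)$, so this function lies in $H^0(X_F,\cO)^{\times}=\Q_p^{\times}$.
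\end{proof}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:pf}

Let $h$ be the dimension of $\mathbb{H}$. We may assume $h\ge1$.

\begin{construction}
The period map from the generic fiber of $D$ to the Lagrangian Grassmannian is \'etale (\cite[Proposition~5.17]{RZ}). So the given open set contains a closed polydisc on which affine coordinates $y_1,\dots,y_{d_h}$ of the Grassmannian are coordinates centered at the origin. Choose large real numbers $\rho_i$ such that $1,\rho_1,\dots,\rho_{d_h}$ are linearly independent over $\Q$. By density, there are deformations $H_n$ in this polydisc and points $z_n\in Z(C)$ such that
\[
\lim v(y_i(H_n))=\rho_i,\qquad H_n\text{ is isogenous to }H'_n:=H_{z_n}.
\]
The group $j_0^*H$ is a deformation of $\mathbb{H}$ over $\cO_{F^{\sharp}}$. Its Hodge filtration is a Lagrangian $\Lambda$ whose coordinates have valuations $\rho_i$. In particular, they are algebraically independent over $C$. The same construction with any other ultrafilter also gives a deformation of $\mathbb{H}$, so $\cE=\cE(H)$ has constant polygon on $S$.

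We may assume $\End(H_n)[1/p]=\Q_p$. Otherwise, choose elements of these algebras in the unit sphere of a complement of $\Q_p$ in $\End(\mathbb{H})[1/p]$. Their limit is not a scalar and preserves $\Lambda$. By algebraic independence, it preserves every Lagrangian, hence every line, which is absurd.

Thus the isogenies respect the polarizations up to scalars. After multiplying them by powers of $p$, we are in the situation of Notation~\ref{not:seq}. By the Cartan decomposition, we may arrange that $T(H_n)$ has a symplectic basis $e_1,\dots,e_h,e_h^*,\dots,e_1^*$ such that $T(H'_n)$ has the basis
\begin{equation}\label{eq:Cartan}
p^{-\lambda_1}e_1,\dots,p^{-\lambda_h}e_h,\ p^{\lambda_h+\epsilon}e_h^*,\dots,p^{\lambda_1+\epsilon}e_1^*.
\end{equation}
Here $\lambda_1\ge\dots\ge\lambda_h\ge0$ are sequences of integers and $\epsilon\in\{0,1\}$. We regard the $e_i$ as sections of $\cE$, and put
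\[
L_a=\cO e_1\oplus\dots\oplus\cO e_a,\qquad\cE_a=L_a^{\perp}/L_a\qquad(0\le a\le h).
\]
\end{construction}

\subsection{Determination of the weighted structures}

\begin{lem}\label{lem:flag}
On $X_F$, each $L_a$ is a subbundle, and $\cE_a$ has slopes in $(0,1)$. Moreover:
\begin{enumerate}
\item Put $F_0=C^{\flat}$ and $F_{a+1}=F_a(e_{a+1})$, where $e_{a+1}$ is regarded as a section of $\cE_a$. Then $L_a$ and $\cE_a$ are defined over $F_a$. The field $F_a$ is generated over $C^{\flat}$ by $d_h-d_{h-a}$ elements, and $\rr F_a=1+d_h-d_{h-a}$.
\item Suppose that $\cE_a$ is not semistable, and let $\sigma_a$ be its least slope. Then, for $i\le a$ and $s\in[\sigma_a,1/2)$, the bundle $L_i$ is a subbundle of $\cE^{\le s}$, and $\cE_i^{\le s}=\cE^{\le s}/L_i$.
\end{enumerate}
\end{lem}
\begin{proof}
We argue by induction on $a$, the case $a=0$ being clear. The classes of $e_i,e_i^*$ for $i>a$ form a basis of $\cE_a$ outside $\infty$. The section $e_{a+1}$ does not vanish at $\infty$ either, since there is no non-zero map $\cO(1)\to\cE_a$. So $L_{a+1}$ is a subbundle. The bundle $\cE_{a+1}$ contains a trivial subsheaf of full rank and is symplectic, so its slopes lie in $[0,1]$.

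The field $F_{a+1}$ is generated over $F_a$ by $\deg\cE_a=h-a$ elements. The Lagrangian $\Lambda$ contains the fiber of $L_{a+1}$ at $\infty$. It is therefore a point of a Lagrangian Grassmannian of dimension $d_{h-a-1}$ over $F_{a+1}^{\sharp}$. By the choice of the $\rho_i$ and (\ref{eq:Abh}),
\[
1+d_h\le\rr F_{a+1}+d_{h-a-1}\le\rr F_a+(h-a)+d_{h-a-1}=1+d_h.
\]
This proves (i), and shows that $e_{a+1}$ is generic over $F_a$. If $\cE_{a+1}$ is not semistable, Theorem~\ref{thm:gen} shows that $0<\sigma_a\le\sigma_{a+1}<1/2$, and gives (ii) for $a+1$.
\end{proof}

If $\cE_a$ is semistable, we put $\sigma_a=1/2$. In all cases, we put $Q_a=\cE_a^{\le\sigma_a}$. After shrinking $\mathbb{N}$, the assertions on subbundles in Lemma~\ref{lem:flag} hold over $X_S$, and the $Q_a$ are semistable there (\S~\ref{subsec:pdiv}).

\begin{dfn}
A weighted structure at time $\tau$ is \emph{of type $a$} if it has the following form.
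\begin{enumerate}
\item[(A)] If $\cE_a$ is semistable, there is one summand, with the filtration
\[
L_1\subset\dots\subset L_a\subset L_a^{\perp}\subset\dots\subset L_1^{\perp}\subset\cE
\]
and the weights $\lambda_1,\dots,\lambda_a,w,\tau-\lambda_a,\dots,\tau-\lambda_1$, where $w=\tau/2$.
\item[(B)] Otherwise, $\cE=\cE'\oplus\cE^{\circ}\oplus\cE''$. The summand $\cE'$ maps isomorphically onto $\cE^{\le\sigma_a}$. It has the filtration $L_1\subset\dots\subset L_a\subset\cE'$, with weights $\lambda_1,\dots,\lambda_a,w$ for some $w$. The summand $\cE''$ is isomorphic to $\cE'^*$, with the dual filtration and the weights $\tau-w,\tau-\lambda_a,\dots,\tau-\lambda_1$. Finally, $\cE^{\circ}$ is a direct sum of semistable summands with slopes in $(\sigma_a,1-\sigma_a)$, each with some weight.
\end{enumerate}
In both cases, all graded pieces are semistable, and $w$ is the weight of $Q_a$. We say that the structure \emph{merges down to $b\le a$} if $\lambda_i-w$ tends to $\infty$ for $i\le b$ and is bounded for $b<i\le a$.
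\end{dfn}

\begin{lem}\label{lem:times}
There are integers $h=a_{-1}\ge a_0>a_1>\dots>a_l=0$ and sequences $\tau_0=0,\tau_1,\dots,\tau_l$, with $\tau_{j+1}-\tau_j\to\infty$, such that time $\tau_j$ is described by a structure of type $a_{j-1}$ which merges down to $a_j$.
\end{lem}
\begin{proof}
We first show that time $0$ is described by the structure of type $h$. Let $f$ be a basis adapted to its full flag. By (\ref{eq:mu}) for $H$, the basis $e_1,\dots,e_1^*$ is equivalent to $f$, and the transition matrix is triangular. Since the weights decrease, the equivalence persists after both bases are rescaled as in (\ref{eq:Cartan}). By (\ref{eq:mu}) for $H'$, the basis (\ref{eq:Cartan}) is equivalent to $m$. This proves the claim. We let $a_0$ be the number of $i$ with $\lambda_i\to\infty$.

Next, consider a structure of type $a$ which merges down to $b$. We construct a structure of type $b$ with the same coarse filtration and weights. All splittings below exist by Theorem~\ref{thm:fam}, because the subbundle has larger slopes than the quotient.
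\begin{itemize}
\item If $\cE_b$ is semistable, then so is $\cE_a$ by Lemma~\ref{lem:flag}~(ii). We just forget the steps between $L_b$ and $L_b^{\perp}$.
\item Suppose that $\cE_a$ is semistable and $\cE_b$ is not. Put $\cE''=\cE^{\ge1-\sigma_b}$, filtered by the $\cE''\cap L_i^{\perp}$. Let $\cE'\subset L_b^{\perp}$ be the inverse image of a splitting of $\cE_b\to Q_b$. The map $\cE''^{\perp}\cap L_b^{\perp}\to\cE''^{\perp}/\cE''$ is surjective with kernel $Q_b^*$. Let $\cE^{\circ}$ be the image of a splitting. Then $L_i^{\perp}=\cE'\oplus\cE^{\circ}\oplus(\cE''\cap L_i^{\perp})$ for $i\le b$. We give the weight $\tau/2$ to $Q_b$, to $Q_b^*$, and to the semistable summands of $\cE^{\circ}$.
\item Suppose that $\cE_a$ is not semistable. Then $\cE'/L_b$ is an extension of $Q_b$ by $\cE'^{>\sigma_b}$. The inverse image of a splitting is the new $\cE'$. The semistable summands of its complement $\cE'^{>\sigma_b}$ are added to $\cE^{\circ}$. These summands and $Q_b$ receive the weight $w$. We decompose $\cE''$ dually.
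\end{itemize}

Thus time $\tau_j$ is also described by a structure of type $b=a_j$. If $b=0$, we stop. Otherwise $\lambda_b-w\to\infty$, and we put
\[
t=\lfloor(\lambda_b-w)/\sigma_b\rfloor,\qquad\tau_{j+1}=\tau_j+t.
\]
Here we use $\sigma_b>0$. The pieces $L_i/L_{i-1}$ have slope $0$, so their weights do not move. The weight of $Q_b$ becomes $w+\sigma_bt$, which differs from $\lambda_b$ by less than $1$. The dual pieces behave symmetrically, so $(*)$ still holds. By Proposition~\ref{prop:flow}, time $\tau_{j+1}$ is described by a structure of type $b$. It merges down to the number $a_{j+1}<b$ of indices $i$ with $\lambda_i-\lambda_b\to\infty$.
\end{proof}

\subsection{Count of valuations}

After shrinking $\mathbb{N}$, the points $z_n\in\overline{\mathcal{A}}_g(\cO_C)$ factor through one affine open subscheme $\mathrm{Spec}\,\mathcal{B}$. They define a homomorphism $z:\mathcal{B}\to R$. For $j\ge1$, let $K_j\subset F$ be the field generated by $j_{\tau_j}(z(\mathcal{B}))$. Let $K_0^{\sharp}\subset F^{\sharp}$ be the field generated by $C$ and $j_0(z(\mathcal{B}))$, and let $K_0\subset F$ be its tilt. We put
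\[
r_0=\rr K_0-1,\qquad r_j=\rr K_j\quad(j\ge1).
\]

\begin{lem}\label{lem:upper}
We have $r_0+\dots+r_l\le\dim Z$.
\end{lem}
\begin{proof}
For each $j$, choose $r_j$ elements $f_{ji}\in\mathcal{B}\otimes\cO_C$ such that the numbers $\lim p^{\tau_j}v(f_{ji}(z_n))$ are finite and linearly independent over $\Q$. For $j=0$, we require independence modulo $\Q$. Suppose that
\[
\sum_{j,i}c_{ji}\,v(f_{ji}(z_n))=q
\]
for all $n$ in a member of the ultrafilter, where $c_{ji}\in\Z$ and $q\in\Q$. Taking the limit gives $c_{0i}=0$ and $q=0$. Multiplying successively by $p^{\tau_1},\dots,p^{\tau_l}$ and taking limits, we see that all $c_{ji}$ vanish.

Hence, for any non-zero polynomial over $C$ in the $f_{ji}$, its terms have distinct valuations at some $z_n$. So the $f_{ji}$ satisfy no algebraic relation on $Z$.
\end{proof}

\begin{lem}\label{lem:lower}
For $0\le j\le l$, we have $r_j\ge\delta(\cE_{a_j})-\delta(\cE_{a_{j-1}})$.
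\end{lem}
\begin{proof}
Write $a=a_{j-1}$, $b=a_j$, $\tau=\tau_j$, and $\Gamma=(j_{\tau}^*H')^{\lol}$. The map $j_{\tau}$ factors through the ultrapower of $\cO_C$. This is a henselian valuation ring, over which $H'=(z^*G)^{\lol}$. By (\ref{eq:ll}), $\Gamma=(j_{\tau}^*z^*G)^{\lol}$. So $\Gamma$ is defined over the ring of integers of $K_j$, or of $K_0^{\sharp}$ if $j=0$. By Lemma~\ref{lem:desc}, the same holds for its polarization and for the elements of $T(\Gamma)$.

Let $K\subset F$ be generated by $K_j$ and $F_b$. Then the symplectic bundle $\cE(\Gamma)$, and its sections coming from $T(\Gamma)$, are defined over $K$. To obtain $K$ from $K_j$, we adjoin $d_h-d_{h-b}$ elements, and also $p^{\flat}$ if $j\ge1$. Hence
\[
\rr K\le r_j+1+d_h-d_{h-b}.
\]
Suppose that $F_a$ lies in a field generated over $K$ by $c$ elements. Since $\rr F_a=1+d_h-d_{h-a}$, we then have
\begin{equation}\label{eq:count}
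r_j\ge d_{h-b}-d_{h-a}-c.
\end{equation}
To find $c$, we apply Proposition~\ref{prop:lim} to the structure of Lemma~\ref{lem:times}, and pass to the subquotient with slopes in $(0,1)$.

\emph{Case (A): $\cE_a$ is semistable.} We have $\gr\cE_F=\cO^b\oplus\cE_b\oplus\cO(1)^b$. We obtain an isomorphism $\cE_b\cong\cE(\Gamma)$ over $F$. It respects the forms up to $\Q_p^{\times}$, and it maps $e_{b+1},\dots,e_a$ into $T(\Gamma)[1/p]$. By Lemma~\ref{lem:sim}, it is defined over a field generated over $K$ by $c=d_{h-b}-\delta(\cE_b)$ elements. The sections $e_{b+1},\dots,e_a$ of $\cE_b$ are defined over this field, which therefore contains $F_a$. Since $\delta(\cE_a)=d_{h-a}$, the assertion follows from (\ref{eq:count}).

\emph{Case (B): $\cE_a$ is not semistable.} Put $\sigma=\sigma_a$ and $\cH=\cE'/L_b=\cE_b^{\le\sigma}$. Then
\[
\gr\cE_F=\cO^b\oplus\cH\oplus\cE^{\circ}\oplus\cH^*\oplus\cO(1)^b.
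\]
We obtain an isomorphism $\cH\cong\cE(\Gamma)^{\le\sigma}$ over $F$ which maps $e_{b+1},\dots,e_a$ into the image of $T(\Gamma)[1/p]$. Adjoining $\deg^+\End(\cH)$ elements to $K$, we may assume that this isomorphism is defined, and hence so are the images of these sections in $\cH$.

Now let $b\le i<a$, and suppose that we have already adjoined $F_i$. The image of $e_{i+1}$ in $\cE_i^{\le\sigma}=\cH/(L_i/L_b)$ is defined over the current field. By Lemma~\ref{lem:def}~(iv), we obtain $F_{i+1}$ by adjoining $\deg\cE_i^{>\sigma}=h-i-\deg\cH$ more elements. So we may take
\[
c=\deg^+\End(\cH)+d_{h-b}-d_{h-a}-(a-b)\deg\cH,
\]
and (\ref{eq:count}) becomes
\begin{equation}\label{eq:B}
r_j\ge(a-b)\deg\cH-\deg^+\End(\cH).
\end{equation}

It remains to compute the right side. Let $s_1\le\dots\le s_u$ be the slopes of $\cH$, and let $s'_1\le\dots\le s'_u$ be those of $\cH':=\cO^{a-b}\oplus Q_a$. They have the same sum. By Theorem~\ref{thm:gen}, the first $h-b$ slopes of $\cE_b$ and of $\cO^{a-b}\oplus\cE_a\oplus\cO(1)^{a-b}$ differ only in that the $s_i$ are replaced by the $s'_i$. Since $\deg^+\End(\cH)=\sum_i(2i-u-1)s_i$, we get
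\[
\delta(\cE_b)-\delta(\cE_a)=\sum_i2i(s'_i-s_i)=\deg^+\End(\cH')-\deg^+\End(\cH).
\]
Finally $\deg^+\End(\cH')=(a-b)\deg Q_a=(a-b)\deg\cH$. So (\ref{eq:B}) is the assertion.
\end{proof}

\begin{proof}[{Proof of Theorem~\ref{thm:local}}]
By Lemmas~\ref{lem:upper} and \ref{lem:lower},
\[
\dim Z\ge\sum_{j=0}^{l}\bigl(\delta(\cE_{a_j})-\delta(\cE_{a_{j-1}})\bigr)=\delta(\cE_0)-\delta(\cE_h)=\delta(\cE(\mathbb{H})).\qedhere
\]
\end{proof}

\end{document}
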